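\documentclass[reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ti}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\cn}{\operatorname{cn}}
\newcommand{\dn}{\operatorname{dn}}
\newcommand{\saw}[1]{\langle #1\rangle}

\begin{document}

\title[Thermodynamics of Heisenberg chains]
{Baxter's $TQ$-equation and the thermodynamics of Heisenberg chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the free energy of the spin-$1/2$ XYZ chain for all real couplings
and all temperatures. It is given by the non-linear integral equation predicted
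by Kl\"umper and by Destri and de Vega or, for the XXZ chain with
$|\Delta|\geq 1$ in any longitudinal field, by the thermodynamic Bethe ansatz
equations of Gaudin and Takahashi. The proof uses complete positivity to locate
the zeros of the dominant solution to the $TQ$-equation for an inhomogeneous
eight-vertex model. As a consequence, we prove the low-temperature law with
central charge $1$ for the XXZ chain throughout the range $-1<\Delta\leq 1$,
which includes the Heisenberg antiferromagnet.
\end{abstract}

\maketitle

\section{Introduction}

The XYZ spin chain has the Hamiltonian and free energy
\begin{equation}\label{ham}
\begin{split}
H_N&=\sum_{j=1}^{N-1}\left(J_x\sigma_j^x\sigma_{j+1}^x+J_y\sigma_j^y\sigma_{j+1}^y
+J_z\sigma_j^z\sigma_{j+1}^z\right),\\
f(\beta)&=-\lim_{N\rightarrow\infty}\frac{\log\Tr e^{-\beta H_N}}{\beta N}.
\end{split}
\end{equation}
When $J_x=0$ it reduces to free fermions, and \cite{ka,lsm}
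\begin{equation}\label{xy}
f(\beta)=-\frac1{\pi\beta}\int_0^\pi\log\left(2\cosh\left(\beta|J_y+J_ze^{\ti t}|\right)\right)dt.
\end{equation}
For general couplings, Baxter \cite{b1} related $H_N$ to the eight-vertex model
and found the ground state energy $e_0=f(\infty)$.

Two kinds of substitutes for \eqref{xy} have been proposed. Gaudin \cite{g},
Takahashi \cite{t1} and Takahashi and Suzuki \cite{ts} adapted the work of Yang
and Yang on the Bose gas \cite{yy2}. Their integral equations, known as the
thermodynamic Bethe ansatz, rest on the string hypothesis for the Bethe roots.
The second approach \cite{su,ko,t3} expresses $f$ through the largest eigenvalue
of a so-called quantum transfer matrix. Kl\"umper \cite{k1,k2} and Destri and de
Vega \cite{dv1,dv2} reduced this eigenvalue problem to one integral equation.
With the contour placed on the real axis, it reads
\begin{equation}\label{ddv}
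Z(x)=-bE(x)+2\int_{-\infty}^\infty G(x-y)\operatorname{Im}\log\big(1+e^{\ti Z(y)}\big)\,dy,
\end{equation}
where $b$ is proportional to $\beta$ and the functions $E$ and $G$ are given in
\S\ref{ns}. Here, the unproved input is the position of the zeros of the largest
eigenvalue and of the associated $Q$-function. A similar assumption leads back to
the thermodynamic Bethe ansatz \cite{k1,kss}.

For the Bose gas, the result of Yang and Yang was proved in \cite{dlp}. For spin
chains, the closest rigorous work that we know of is due to G\"ohmann, Goomanee,
Kozlowski and Suzuki \cite{ggks}, who justified the second approach for the XXZ
chain at sufficiently high temperature. The corresponding integral equations are
analysed at low temperature in \cite{fgk}. For the isotropic ferromagnet, the
leading low-temperature term was obtained by other methods in \cite{ns}.

Our aim is to prove exact formulas for $f$ with no restriction on the temperature
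or the couplings. We start from the scalar $TQ$-equation of the inhomogeneous
eight-vertex model. Rosengren \cite{r} solved this equation by pfaffians for the
special eigenvalue that describes the ground state of the supersymmetric chain.
Positive temperature calls for a different eigenvalue, which is not known
explicitly. What replaces an explicit formula is positivity: when the
inhomogeneities come in conjugate pairs, the transfer matrix is a completely
positive map for all real values of the spectral parameter.

In \S\ref{qs}, we deduce that the dominant eigenvalue is positive on the real
line, see Proposition~\ref{pp}. We construct its $Q$-function without assuming
the existence of a $Q$-operator, and show in Theorem~\ref{rt} that all its zeros
are real. This leads to a version of \eqref{ddv} for finite chains, see
Proposition~\ref{zp}. The link to the free energy is Proposition~\ref{tp}.
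Completely positive transfer maps are familiar from the theory of finitely
correlated states \cite{fnw}, and the idea of following a Perron--Frobenius
eigenvector along a path of parameters goes back to \cite{yy1}.

In \S\ref{as}, we turn to statistical mechanics. Our main result,
Theorem~\ref{mt}, expresses $f(\beta)$ through a uniquely specified solution
of \eqref{ddv}. In Theorem~\ref{ct}, we obtain the low-temperature behaviour of
the critical XXZ chain predicted in \cite{t2,a,bcn}. For $J_x=J_y=J_z=1$, it reads
$$f(\beta)=1-4\log 2-\frac1{12\beta^2}+o(\beta^{-2}).$$
Corollary~\ref{sc} treats the sine-Gordon scaling limit, in a range that contains
the supersymmetric chain. Finally, Theorem~\ref{gt} establishes the equations of
Gaudin and Takahashi for $|\Delta|\geq 1$, for both signs of the interaction and
any longitudinal field. We bypass the string hypothesis rather than prove it, and
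we do not treat a magnetic field when $|\Delta|<1$.

\section{Preliminaries}

\subsection{Notation}\label{ns}

The free energy is unchanged if we permute the couplings or change the signs of
two of them. We may thus assume that $|J_x|\leq J_y\leq J_z$. If $J_x>-J_y$, then
up to a positive factor
\begin{equation}\label{par}
(J_x,J_y,J_z)=(\cn\lambda,\dn\lambda,1),\qquad 0\leq k\leq 1,\quad 0\leq\lambda<2K,
\end{equation}
where $k$ is the modulus of the Jacobi functions and $K$, $K'$ are the complete
elliptic integrals. We write
$$r=\frac{2K}\lambda\in(1,\infty],\qquad L=\frac{\pi K'}{\lambda}\in(0,\infty],\qquad
v=\frac{2\pi\sn\lambda}{\lambda}.$$
The cases $k=0$ and $k=1$ are XXZ chains with $\Delta=\cos\lambda$, $L=\infty$
and $\Delta=\cosh\lambda$, $r=\infty$, respectively. The isotropic chain has
$\lambda=0$, $r=L=\infty$ and $v=2\pi$. The supersymmetric chain has $r=3$, and
$J_x\geq 0$ is equivalent to $r\geq 2$. Apart from the elementary Ising case, the
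remaining couplings $J_x=-J_y$ correspond to $r=\infty$ with $\beta<0$; they are
covered in \S\ref{fs}. Recall that $f$ and $e_0$ depend continuously on all
parameters.

We write $\saw t$ for the representative of $t$ mod $2\pi$ in $[-\pi,\pi)$. Away
from its jumps, $\saw t=2\operatorname{Im}\log(1+e^{\ti t})$. Its periodic
primitive with mean zero is
$$\Phi(t)=\frac{\saw t^2}2-\frac{\pi^2}6.$$

Fourier transforms are normalized as $\hat g(\xi)=\int g(x)e^{-\ti\xi x}\,dx$.
For $2L$-periodic functions, we integrate over one period and take
$\xi\in(\pi/L)\mathbb Z$; sums over $\xi$ refer to this lattice. Convolutions are
always over $\mathbb R$, as principal values when necessary. Let
$s(x)=1/(2\pi\cosh x)$, so that $\hat s(\xi)=1/(2\cosh(\pi\xi/2))$. For
$0<y<\pi r$, define $a_y$ and $G$ by
$$\hat a_y(\xi)=\frac{\sinh(\xi(\pi r/2-y))}{\sinh(\pi r\xi/2)},\qquad
\hat G=\frac{\hat a_\pi}{1+\hat a_\pi}
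=\frac{\sinh(\pi(r-2)\xi/2)}{\sinh(\pi(r-1)\xi/2)}\,\hat s,$$
taking limits if $r=\infty$. Explicitly,
$$a_y(x)=\frac{1}{\pi r}\,\frac{\sin(2y/r)}{\cosh(2x/r)-\cos(2y/r)}.$$
For finite $r$, $G$ is analytic and exponentially decreasing in a strip. For
$r>2$, it is the convolution of $s$ with a positive function, which tends in $L^1$
to a Cauchy density as $r\rightarrow\infty$. It follows that $G$ and its
derivatives depend continuously in $L^1$ on $r\in(1,\infty]$, that $xG'(x)$ is
integrable, and that $G*g$ is real-analytic for bounded $g$. Moreover,
\begin{equation}\label{gp}
G\geq 0\quad\text{and}\quad 0\leq\hat G\leq 1/2\qquad\text{if }r\geq 2.
\end{equation}

Finally, let
$$E(x)=E_0(x)=\sum_{m\in\mathbb Z}\frac1{\sinh(x+2mL)},\qquad
E_\eps(x)=\frac1\eps\sum_{m\in\mathbb Z}\arctan\frac{\sin\eps}{\sinh(x+2mL)},$$
where only $m=0$ is kept if $L=\infty$. For $0<\eps\leq\pi/2$,
\begin{equation}\label{ef}
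\hat E=-\ti\pi\tanh\frac{\pi\xi}2,\qquad \ti\xi\hat E_\eps=\frac\pi\eps(1-C_\eps),
\qquad C_\eps(\xi)=\frac{\cosh(\xi(\pi/2-\eps))}{\cosh(\pi\xi/2)}.
\end{equation}

\subsection{Theta functions}

Until \S\ref{ls}, we assume that $r$ and $L$ are finite. Let $\theta_1,\dots,\theta_4$
be Jacobi's theta functions, and put
$$\tau=\frac{\ti\pi r}{2L},\qquad p=e^{\ti\pi\tau},\qquad \eta=\frac{\ti\pi}2,\qquad
[x]=\theta_1\left(\frac{\pi x}{2L}\Big|\tau\right).$$
The function $[x]$ is odd, is real on $\mathbb R$ and satisfies
$$[x+2L]=-[x],\qquad [x+\ti\pi r]=-p^{-1}e^{-\ti\pi x/L}[x].$$
Let $\Theta_n$ be the $n$-dimensional space of entire functions with the same
quasi-periodicity as $[x]^n$. Modulo the lattice $2L\mathbb Z+\ti\pi r\mathbb Z$,
a non-zero element of $\Theta_n$ has $n$ zeros, and their sum is $0$.

We write $\ell_y(x)=\log|[x+\ti y]|$. For $0\leq y<\pi r$, the product formula
for $\theta_1$ gives
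\begin{equation}\label{lf}
\ell_y(x)=\text{const}+\frac{\pi y}{2L}
-\frac\pi L\sum_{\xi>0}\frac{\cosh(\xi(\pi r/2-y))}{\xi\sinh(\pi r\xi/2)}\cos(\xi x).
\end{equation}
Hence, for $0<y<\pi r$, the function
\begin{equation}\label{arg}
\dot\ell_y(x):=\partial_y\ell_y(x)=\mp\partial_x\arg[x\pm\ti y]
\end{equation}
has Fourier coefficient $\pi$ at $\xi=0$ and $\pi\hat a_y(\xi)$ at $\xi\neq 0$.

\subsection{The eight-vertex model}

The facts in this subsection are classical, see \cite{b1,b2} and
\cite[Ch.~10]{b3}. Let $V=\mathbb C^2$ and
$(\sigma_1,\dots,\sigma_4)=(1,\sigma^z,\sigma^y,\sigma^x)$. The $R$-matrix is
$$R(x)=\frac{[2\eta]}2\sum_{j=1}^4
\frac{\theta_j(\pi x/2L|\tau)}{\theta_j(\pi\eta/2L|\tau)}\,\sigma_j\otimes\sigma_j.$$
Up to the scaling of $x$ and $\eta$, these are the weights of \cite[\S4.3]{r}.
By the Yang--Baxter equation, the transfer matrices
$\Tr_0R_{01}(x+w_1)\dotsm R_{0m}(x+w_m)$ commute for different $x$, and their
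spectrum does not depend on the order of the $w_j$. If $P$ is the permutation
operator, then
\begin{gather}
\label{ru}R(\eta)=[2\eta]P,\qquad R(\eta+x)R(\eta-x)=[2\eta+x][2\eta-x],\\
\label{rc}\sigma^yR(x)^t\sigma^y=-R(-x),\qquad\overline{R(x)}=-R(-\bar x).
\end{gather}
In \eqref{rc}, the transposition and the conjugation by $\sigma^y$ each act on a
single factor, and it does not matter which. The second identity holds since
$\tau$ and $\eta$ are imaginary. Note that, for real $x$, $R(x+\eta)$ is
$|[x+2\eta]|$ times a unitary matrix. The Hamiltonian appears in the expansion
\begin{equation}\label{rh}
\frac{PR(\eta-\ti\eps)}{[2\eta]}=1-\eps\mathsf h+O(\eps^2),\qquad
\mathsf h=c+\frac1v\sum_{\alpha=x,y,z}J_\alpha\,\sigma^\alpha\otimes\sigma^\alpha,
\end{equation}
where $c=\dot\ell_\pi(0)/2$.

We also need Baxter's vectors
$X(t)=(\theta_1(\pi t/2L|2\tau),\theta_4(\pi t/2L|2\tau))\in V$. They never
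vanish, and they satisfy
\begin{gather}
\label{xq}X(t+2L)=-\sigma^zX(t),\qquad
X(t\pm\ti\pi r)=\pm\ti p^{-1/2}e^{\mp\ti\pi t/2L}\sigma^xX(t),\\
\label{xr}R(x)\,X(t)\otimes X(t\pm(x+\eta))=[x+\eta]\,X(t\pm2\eta)\otimes X(t\pm(x-\eta)).
\end{gather}

\section{The quantum transfer matrix}\label{qs}

\subsection{Positivity}

Fix an even positive integer $n$. For real $\eps$, let $w=\eta-\ti\eps$ and
\begin{equation}\label{qtm}
\mathbf T(x)=\Tr_0R_{01}(x+w)\dotsm R_{0n}(x+w)R_{0,n+1}(x-w)\dotsm R_{0,2n}(x-w).
\end{equation}
Let $M_{ab}(x)\in\operatorname{End}(V^{\otimes n})$ be the entries of
$M(x)=R_{01}(x+w)\dotsm R_{0n}(x+w)$, viewed as a matrix in the space $V_0$.
For real $x$, \eqref{rc} gives
\begin{equation}\label{rs}
\overline{R_{0j}(x+w)}^{\,t_0}=\sigma_j^yR_{0j}(x-w)\sigma_j^y.
\end{equation}
Thus, after reversing the last $n$ sites and conjugating them by $\sigma^y$,
$\mathbf T(x)$ becomes $\sum_{a,b}M_{ab}\otimes\overline{M_{ab}}$. In other
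words, we may identify $V^{\otimes 2n}$ with $\operatorname{End}(V^{\otimes n})$
so that
\begin{equation}\label{cp}
\mathbf T(x)\rho=\sum_{a,b}M_{ab}(x)\,\rho\,M_{ab}(x)^*,\qquad x\in\mathbb R.
\end{equation}
Under this identification, the trace is proportional to the product of the skew
forms pairing the sites $j$ and $2n+1-j$. For a Pauli matrix $\sigma$,
conjugation by $\sigma^{\otimes n}$ corresponds to the operator
$\sigma^{\otimes 2n}$.

We use the Perron--Frobenius theorem of Evans and H\o egh-Krohn \cite{eh} in the
following form. If the matrices $A_i$ have no common non-trivial invariant
subspace, then the spectral radius of $\rho\mapsto\sum_iA_i\rho A_i^*$ is an
algebraically simple eigenvalue, with positive definite left and right
eigenvectors.

\begin{proposition}\label{pp}
The operators $\mathbf T(x)$ have common left and right eigenvectors that are
positive definite, invariant under $\sigma^{\otimes 2n}$ for each Pauli matrix
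$\sigma$, and real-analytic in $\eps$. The eigenvalue $T(x)$ is an even entire
function. For real $x$, it is strictly positive and equals the spectral radius
of $\mathbf T(x)$.
\end{proposition}

\begin{proof}
By analyticity, the span of the matrices $M_{ab}(x)$, $0\leq x\leq 1$, contains
$M_{ab}(\eta-w)$. By \eqref{ru}, the latter are multiples of the cyclic shift
composed with the four matrix units at one site. They generate
$\operatorname{End}(V^{\otimes n})$. The Perron--Frobenius theorem therefore
applies to $\int_0^1\mathbf T(x)\,dx$. Since its leading eigenvalue is simple,
the eigenvectors of trace one are analytic in $\eps$, and are eigenvectors of the
operators $\mathbf T(x)$ and $\sigma^{\otimes 2n}$, which commute with the
integral. By positivity, the eigenvalue of $\sigma^{\otimes 2n}$ is $1$.

If a positive map has a positive definite eigenvector, the eigenvalue is the
spectral radius. By \eqref{cp}, it can vanish only if $M(x)=0$. This does not
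happen, since a partial trace of $RR^*$ is a positive multiple of the identity,
and hence $\Tr MM^*>0$. Finally, \eqref{rc} and the cyclicity of the trace show
that $\mathbf T(-x)$ is similar to the transpose of $\mathbf T(x)$. Thus, $T$ is
even.
\end{proof}

\subsection{The $TQ$-equation}

With $\phi(x)=[x+w]^n[x-w]^n$, Baxter's equation is
\begin{equation}\label{tq}
T(x)Q(x)=\phi(x-\eta)Q(x+2\eta)+\phi(x+\eta)Q(x-2\eta).
\end{equation}
We solve it using the product vectors from \cite{b2}. We do not need to know
whether these span the whole space.

\begin{lemma}\label{ql}
For $0\leq\eps\leq\pi/2$, there is a non-zero solution $Q\in\Theta_n$ of
\eqref{tq} that is even, is real on $\mathbb R$, depends continuously on $\eps$
and equals $[x]^n$ for $\eps=0$.
\end{lemma}

\begin{proof}
For generic $t$, let $t_j=t-2j\eta$ and
$$\Psi(x)=X(t_1+x)\otimes\dots\otimes X(t_n+x)\otimes X(t_n-x)\otimes\dots\otimes X(t_1-x).$$
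We claim that $\Psi$ satisfies \eqref{tq}, with $T$ replaced by $\mathbf T$.
Put $(e_j,y_j)=(1,x+w)$ for $j\leq n$ and $(e_j,y_j)=(-1,x-w)$ for $j>n$, and let
$u_j=t_n-w-\eta+2|j-n|\eta$. Then $u_{j-1}=u_j+2e_j\eta$, $u_0=u_{2n}$, and the
$j$th factor of $\Psi$ is $\psi_j(x)=X(u_j+e_j(y_j+\eta))$.

Applying $R_{0j}(y_j)$ to $\psi_j(x)$ gives a matrix acting on $V_0$, with entries
in $V_j$. By \eqref{xr}, it maps $X(u_j)$ to
$[y_j+\eta]X(u_{j-1})\otimes\psi_j(x-2\eta)$. By \eqref{rc}, its adjugate is
obtained in the same way from $-R_{0j}(-y_j)$. Using \eqref{xr} with the opposite
sign, the adjugate maps $X(u_{j-1})$ to $[y_j-\eta]X(u_j)\otimes\psi_j(x+2\eta)$.
Hence, if we complete each $X(u_j)$ to a basis of determinant one, all these
matrices are triangular, with diagonal entries $[y_j\pm\eta]\psi_j(x\mp2\eta)$.
Taking the trace of their product proves the claim.

Let $Q$ be the pairing of $\Psi$ with the left eigenvector from
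Proposition~\ref{pp}. It solves \eqref{tq} and is analytic in $\eps$. By \eqref{xq},
$$\Psi(x+2L)=(\sigma^z)^{\otimes 2n}\Psi(x),\qquad
\Psi(x+\ti\pi r)=p^{-n}e^{-\ti\pi nx/L}(\sigma^x)^{\otimes 2n}\Psi(x),$$
so $Q\in\Theta_n$. If $\eps=0$, then $M(x)$ is a multiple of a unitary matrix for
real $x$, and the left eigenvector is the trace. In that case $Q$ is proportional
to $\prod_j\det(X(t_j+x),X(t_j-x))$. This product is not identically zero and
vanishes to order $n$ at $x=0$, so we can normalize it to be $[x]^n$.

Both \eqref{tq} and $\Theta_n$ are preserved by $Q(x)\mapsto Q(-x)$ and
$Q(x)\mapsto\overline{Q(\bar x)}$. Averaging over these symmetries makes $Q$ even
and real, and does not change it for $\eps=0$. By analyticity, $Q$ vanishes
identically for at most finitely many $\eps\in[0,\pi/2]$. We remove these values
by dividing $Q$ by a real polynomial in $\eps$.
\end{proof}

For real $x$, we can write \eqref{tq} as
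\begin{equation}\label{ta}
T(x)Q(x)=2\operatorname{Re}A(x),\qquad A(x)=[x-\ti\eps]^n[x-\ti(\pi-\eps)]^nQ(x+\ti\pi).
\end{equation}

\begin{theorem}\label{rt}
Let $0<\eps\leq\pi/2$. Modulo periods, the zeros $x_1,\dots,x_n$ of $Q$ are real
and simple. The function $A$ has no real zeros, and $Z=2\arg A$ increases by
$2\pi n$ over a period. It takes each value in $\pi+2\pi\mathbb Z$ exactly once,
and this happens precisely at the zeros of $Q$.
\end{theorem}

\begin{proof}
Let $I$ be the set of $\eps\in(0,\pi/2]$ such that all zeros of $Q$ have
representatives in the strip $|\operatorname{Im}x|<\pi\min(1,r-1)$. By
Lemma~\ref{ql}, $I$ is open and contains all small $\eps$.

Suppose that $\eps\in I$. Since $Q$ is real, the representatives have a real sum,
so $Q$ is proportional to $\prod_j[x-x_j]$. As $0<\pi-\operatorname{Im}x_j<\pi r$,
the function $A$ has no real zeros. By \eqref{arg}, its argument changes by
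$\pi n+\pi n-\pi n$ over a period. Thus, $\operatorname{Re}A$ has at least $n$
distinct zeros in a period. Since $T>0$, \eqref{ta} shows that they are zeros of
$Q$, which has only $n$ zeros in all. This proves all statements for $\eps\in I$.
In particular, $I$ is the set where all zeros are real. It is therefore also
closed, so $I=(0,\pi/2]$.
\end{proof}

\subsection{The counting function}

The zeros of $Q$ are simple, symmetric and have sum $0$ mod $2L$. Hence
$Q(L)\neq0$. Since $A(-x)=\overline{A(x)}$, it follows that $e^{\ti Z(L)}=1$.
From now on, we normalize $Z$ on $(0,2L)$ by $Z(L)=0$ and extend it periodically.
Then $Z$ is odd and $Z(0+)=-\pi n$. As $n$ is even, $\saw Z$ is smooth near $0$.
We write
$$\nu=\frac{Z-\saw Z}{2\pi}.$$
On $(0,L)$, this is a non-decreasing and non-positive integer-valued function.

\begin{proposition}\label{zp}
With $b=2n\eps$, we have
\begin{gather}
\label{fd}Z=-bE_\eps+G*\saw Z,\\
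\label{ft}\log\frac{T(0)}{|[2\eta]|^{2n}}=\log2+ng(\eps)-\frac1\pi\int_0^LE(x)\saw{Z(x)}\,dx,
\end{gather}
where
$$g(\eps)=\frac{2\pi}L\sum_{\xi>0}\frac{\cosh(\pi(r-2)\xi/2)}{\xi\sinh(\pi r\xi/2)}\,(1-C_\eps(\xi)).$$
\end{proposition}

\begin{proof}
By Theorem~\ref{rt} and \eqref{arg}, we have as periodic distributions
$$\nu'=\sum_{j=1}^n\delta_{x_j}-n\delta_0,\qquad
Z'=2n(\dot\ell_\eps+\dot\ell_{\pi-\eps})-2\sum_{j=1}^n\dot\ell_\pi(\,\cdot-x_j)-2\pi n\delta_0.$$
For $\xi\neq0$, this gives
$$\ti\xi(\hat Z+2\pi\hat a_\pi\hat\nu)=2\pi n(\hat a_\eps+\hat a_{\pi-\eps}-1-\hat a_\pi)
=-2\pi n(1+\hat a_\pi)(1-C_\eps).$$
Since $Z$, $\nu$ and $E_\eps$ are odd, \eqref{ef} yields
\begin{equation}\label{be}
Z=-b(E_\eps+a_\pi*E_\eps)-2\pi a_\pi*\nu.
\end{equation}
Inserting $2\pi\nu=Z-\saw Z$ and dividing by $1+\hat a_\pi$, we see that
\eqref{be} is equivalent to \eqref{fd}.

Let $F=\ell_\pi-\ell_0$. Since $A(0)$ is real, \eqref{ta} gives
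$$\log T(0)=\log2+n\ell_\eps(0)+n\ell_{\pi-\eps}(0)+\sum_{j=1}^nF(x_j).$$
By \eqref{fd}, $2\pi\sum_j\delta_{x_j}=2\pi nD-(\saw Z-G*\saw Z)'$, where $D$ is
the smooth periodic function with $\hat D=C_\eps$. All terms are smooth near $0$,
where $F$ has its logarithmic singularity, so we may pair this identity with $F$.
By \eqref{lf}, $(1-\hat G)\hat F=(\pi/\xi)\tanh(\pi\xi/2)$ for $\xi\neq 0$, that
is, $(F-G*F)'=-E$. Consequently,
$$\sum_{j=1}^nF(x_j)=n\int_{-L}^LFD\,dx-\frac1\pi\int_0^LE\saw Z\,dx.$$
Finally, \eqref{lf} and Parseval's formula give
$\ell_\eps(0)+\ell_{\pi-\eps}(0)-2\ell_\pi(0)+\int FD=g(\eps)$.
\end{proof}

\subsection{Relation to the free energy}

The next result justifies exchanging the limits $N\rightarrow\infty$ and
$n\rightarrow\infty$. For another discretization, such an exchange is discussed
in \cite{su}.

\begin{proposition}\label{tp}
If $2n\eps=v\beta$ and $|\eps|$ is small, then
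$$\log\frac{T(0)}{|[2\eta]|^{2n}}=-\beta f(\beta)-cv\beta+O(n\eps^2),$$
uniformly in $n$.
\end{proposition}

\begin{proof}
Let $\mathbf M=R_{01}(w)\dotsm R_{0N}(w)$, acting on $V\otimes V^{\otimes N}$.
We first show that
\begin{equation}\label{sr}
\log T(0)=\lim_{N\rightarrow\infty}\frac1N\log\Tr(\mathbf M\mathbf M^*)^n.
\end{equation}
Let $\mathbf M_1,\dots,\mathbf M_n$ be the copies of $\mathbf M$ on
$V^{\otimes n}\otimes V^{\otimes N}$, where $\mathbf M_j$ acts on the $j$th factor
of $V^{\otimes n}$. By \eqref{cp}, $\Tr(\mathbf T(0)^N1)$ is the squared
Hilbert--Schmidt norm of an $n\times N$ array of $R$-matrices, which can be
written as $\mathbf M_1\dotsm\mathbf M_n$. H\"older's inequality for Schatten
norms then gives
$$T(0)^N\leq\Tr(\mathbf T(0)^N1)=\|\mathbf M_1\dotsm\mathbf M_n\|_2^2
\leq2^{n-1}\Tr(\mathbf M\mathbf M^*)^n.$$
Conversely, we can compute $\Tr(\mathbf M\mathbf M^*)^n$ by first taking the trace
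over each of the $N$ sites. By \eqref{rs}, the result is a fixed linear functional
of $\widetilde{\mathbf T}^N$, where $\widetilde{\mathbf T}$ is $\mathbf T(0)$ with
the parameters $w$ and $-w$ in alternating order. As $\widetilde{\mathbf T}$ has
spectral radius $T(0)$, \eqref{sr} follows.

Move all permutations in $\mathbf M$ to the left and relabel the sites. Then
$\mathbf M$ becomes $[2\eta]^N$ times a permutation times $U_N\dotsm U_1$, where
$U_j$ is the operator \eqref{rh} acting on the sites $j$ and $j+1$. Let
$\mathsf H_j=\mathsf h_{12}+\dots+\mathsf h_{j,j+1}$, $\mathsf H_0=0$ and
$$B_j=e^{\eps\mathsf H_{j-1}}U_j^{-1}e^{-\eps\mathsf H_j}.$$
The $m$-fold commutator of $\mathsf H_{j-1}$ with a two-site operator of norm one
is bounded by $C^mm!$. Hence, $e^{\eps\mathsf H_{j-1}}U_j^{-1}e^{-\eps\mathsf H_{j-1}}$
and, by its Dyson series, $e^{\eps\mathsf H_{j-1}}e^{-\eps\mathsf H_j}$ are bounded
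for $\eps$ in a fixed complex disc, uniformly in $j$. At $\eps=0$, we have $B_j=1$
and $\partial_\eps B_j=0$. Thus, $B_j=1+O(\eps^2)$ uniformly. Since
$$(U_N\dotsm U_1)^{-1}e^{-\eps\mathsf H_N}=B_1\dotsm B_N,$$
the singular values of $U_N\dotsm U_1$ and $e^{-\eps\mathsf H_N}$ agree up to
factors $e^{O(N\eps^2)}$. Inserting this in \eqref{sr} completes the proof.
\end{proof}

\subsection{Passage to the limit}\label{ls}

We now allow $r$ and $L$ to be infinite. By a \emph{solution} of \eqref{fd}, we
mean a real, odd and measurable function, $2L$-periodic if $L<\infty$, that
satisfies the equation outside the poles of $E$. The case $\eps=0$ is \eqref{ddv}.
For any solution, $W=G*\saw Z$ satisfies
\begin{equation}\label{wb}
|W^{(j)}(x)|\leq\pi\|G^{(j)}\|_1,\qquad j\geq 0.
\end{equation}
These bounds do not depend on $b$, $L$ or $\eps$.

\begin{lemma}\label{cl}
For a solution of \eqref{ddv} with $b>0$, the integral
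$\mathcal I(Z)=\int_0^LE\saw Z\,dx$ converges as an improper integral at $0$. For
fixed $r$ and $L$, it is bounded for $b\geq1$.

Let $Z_j$ be solutions of \eqref{fd} with parameters
$(r_j,L_j,b_j,\eps_j)\rightarrow(r,L,b,0)$, where $b>0$. Along a subsequence,
$Z_j$ converges locally uniformly outside the poles to a solution $Z$ of
\eqref{ddv}, and $\saw{Z_j}\rightarrow\saw Z$ almost everywhere. Moreover,
$$\lim_{j\rightarrow\infty}\mathcal I(Z_j)=\begin{cases}
\mathcal I(Z),&\text{if all }\eps_j=0,\\
\mathcal I(Z)+\pi\log2,&\text{if all }\eps_j>0\text{ and }b_j/\eps_j\in4\mathbb Z.
\end{cases}$$
\end{lemma}

\begin{proof}
By \eqref{wb}, for small positive $x$,
$$Z'(x)=\frac{b\sin\eps}{\eps}\,\frac{\cosh x}{\sinh^2x+\sin^2\eps}+O(1+b),$$
and the derivative of the error term is also $O(1+b)$. If $b$ is bounded away from
zero and $x$, $\eps$ are small, it follows that $E/Z'$ is
$\sinh x+\sin^2\eps/\sinh x$ times a function that is uniformly bounded in $C^1$.
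Writing $E\saw Z=(E/Z')\Phi(Z)'$ and integrating by parts, we obtain for small
$\delta$
\begin{equation}\label{os}
\left|\int_{\delta'}^\delta E\saw Z\,dx\right|\leq C\left(\delta+\frac{\eps^2}{\delta'}\right),
\qquad0<\delta'<\delta.
\end{equation}
Since $0<E\leq1/\sinh x$ on $(0,L)$, the case $\eps=0$ gives the first two
statements.

Choose a subsequence such that $\saw{Z_j}$ has a weak-$*$ limit $u$ in $L^\infty$.
Then $Z_j$ converges locally uniformly to $Z=-bE+G*u$. This function is
real-analytic and not constant between the poles, so its level sets are discrete.
Hence $\saw{Z_j}\rightarrow\saw Z$ almost everywhere, and $Z$ solves \eqref{ddv}.

The part of $\mathcal I(Z_j)$ with $x>\delta$ converges by dominated convergence.
If $\eps_j=0$, the rest is $O(\delta)$. If $\eps_j>0$, the interval
$(\Lambda\eps_j^2,\delta)$ contributes $O(\delta+1/\Lambda)$ by \eqref{os}. On the
remaining interval, we substitute $x=\eps_j^2t$. Since
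$Z_j(0+)=-\pi b_j/2\eps_j\in2\pi\mathbb Z$, its contribution tends to
$\int_0^\Lambda\saw{bt}\,dt/t$. As $\Lambda\rightarrow\infty$, this tends to
$\pi\log2$.
\end{proof}

\section{Applications in statistical mechanics}\label{as}

\subsection{Free energy of the XYZ chain}

We can now state our main result. Recall that \eqref{ddv} is the equation
$Z=-bE+G*\saw Z$.

\begin{theorem}\label{mt}
Consider the chain with couplings \eqref{par}. Let $\beta>0$ and $b=v\beta$.
If $r\geq2$, then \eqref{ddv} has a unique solution $Z$. If $r<2$, then among
the solutions that are negative on $(0,L)$ there is one, $Z$, that is pointwise
largest on $(0,L)$. In both cases,
\begin{equation}\label{fe}
f(\beta)=e_0+\frac1{\pi\beta}\int_0^LE(x)\saw{Z(x)}\,dx.
\end{equation}
If $L=\infty$, then $\saw Z$ is integrable and $Z(x)\rightarrow0$ as
$x\rightarrow\infty$.
\end{theorem}

\begin{proof}
\emph{Step 1: a solution satisfying \eqref{fe}.}
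Suppose that $r$ and $L$ are finite, and choose $\eps_n$ so that
$2n\eps_n\rightarrow b$. We apply Lemma~\ref{cl} to the functions in
Proposition~\ref{zp}. The term $\log2$ in \eqref{ft} cancels in the limit. As
$g(0)=0$, Proposition~\ref{tp} gives \eqref{fe}, with $e_0$ replaced by the
constant $-v(c+g'(0)/2)$. The integral is bounded as $\beta\rightarrow\infty$, so
\begin{equation}\label{ez}
e_0=-v\left(c+\tfrac12g'(0)\right).
\end{equation}
If $r$ or $L$ is infinite, we let it tend to infinity through finite values,
keeping $b$ and any finite one of $r$, $L$ fixed. Lemma~\ref{cl} and the continuity
of $f$ and $e_0$ again give a solution satisfying \eqref{fe}. In every case, $\nu$
is non-decreasing and non-positive on $(0,L)$, outside a null set.

\emph{Step 2: uniqueness for $r\geq2$.}
Let $Z$ be any solution with $L=\infty$. By \eqref{gp},
$$|\saw Z|\leq\min(\pi,|Z|)\leq\min(\pi,b|E|)+G*|\saw Z|,\qquad\|G\|_1\leq1/2.$$
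Iterating this inequality shows that $\saw Z$ is integrable. Then \eqref{ddv} gives
$Z(\infty)=0$.

Now let $Z$ and $\tilde Z$ be two solutions, for any $L$. The function
$u=\saw Z-\saw{\tilde Z}$ is in $L^2(-L,L)$, and $Z-\tilde Z=G*u$. Since
$t-\saw t$ is non-decreasing, $(G*u)(G*u-u)\geq0$ pointwise. Together with
\eqref{gp} and Parseval's formula, this gives
\begin{equation}\label{mo}
\int(G*u)^2\,dx\geq\int u\,(G*u)\,dx\geq2\int(G*u)^2\,dx.
\end{equation}
Hence $Z=\tilde Z$.

\emph{Step 3: maximality for $r<2$.}
For $0<y<\pi r/2$, $a_y$ is a positive mixture of centred Gaussians. Indeed, as a
function of $\xi^2/2$, $\hat a_y$ is the Laplace transform of the time when a
Brownian motion started at $y$ leaves $(0,\pi r/2)$ through $0$. This applies to
$\kappa=-a_\pi=a_{\pi(r-1)}$, which has total mass $\kappa_0=2/r-1<1$.

For a function $u$ on $(0,L)$, let $\mathcal K_Lu$ be the convolution of $\kappa$
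with the odd periodic extension of $u$. Then $\mathcal K_L$ is a mixture of
Dirichlet heat operators on $(0,L)$. Its kernel is therefore positive and
increases with $L$. As in \eqref{be}, we may write \eqref{ddv} as
\begin{equation}\label{ab}
Z=-b\,d_L+2\pi\mathcal K_L\nu,\qquad d_L=E-\mathcal K_LE.
\end{equation}
Comparing Fourier transforms, we find that
$$d_L(x)=-\pi\int_0^{\pi(r-1)}\sum_{m\in\mathbb Z}a_y'(x+2mL)\,dy.$$
This is a mixture of normal derivatives, at the endpoint $0$, of the same heat
kernels. Thus, $d_L$ is positive on $(0,L)$ and increases with $L$. For finite
$L$, it has a simple zero at $x=L$.

Let $L$ be finite and put $d_{L,\eps}=E_\eps-\mathcal K_LE_\eps$. As
$\eps\rightarrow0$, we have $d_{L,\eps}\rightarrow d_L$ in $C^1[L/2,L]$. On
$(0,L/2]$, the inequality $\arctan t\leq t$ gives $d_{L,\eps}\leq d_L+o(1)$. Hence
$d_{L,\eps}\leq(1+o(1))d_L$ uniformly on $(0,L)$. We may therefore choose $\eps_n$
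in Step 1 so that
\begin{equation}\label{ec}
2n\eps\,d_{L,\eps}\leq(1-1/n)\,b\,d_L,\qquad0<\eps\leq\eps_n.
\end{equation}

Let $\tilde Z$ be a solution of \eqref{ddv} with parameters $(r,L',b)$, where
$L'\in\{L,\infty\}$, that is negative on $(0,L')$. Then $\tilde\nu\leq0$, so on
$(0,L)$
\begin{equation}\label{sub}
\tilde Z\leq-b\,d_L+2\pi\mathcal K_L\tilde\nu\leq-b\,d_L.
\end{equation}
Fix $n$ and let $Z_\eps$ be the function in Proposition~\ref{zp}. Let $I$ be the
set of $\eps\in(0,\eps_n]$ such that $Z_\eps\geq\tilde Z$ on $(0,L)$. It is clearly
closed. We have $Z_\eps\geq-\pi(n+1)$, and \eqref{ta} shows that
$Z_\eps\rightarrow0$ in $C^1[\delta,L]$ as $\eps\rightarrow0$, for each $\delta>0$.
Since $d_L(0+)=\infty$, \eqref{sub} implies that $I$ contains all small $\eps$.

If $\eps\in I$, then $\nu_\eps\geq\tilde\nu$. Combining \eqref{be}, \eqref{ec} and
\eqref{sub} gives the stronger inequality
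$$Z_\eps-\tilde Z\geq b\,d_L/n.$$
As $Z_\eps$ varies continuously in $C^1[0,L]$ and vanishes at $L$, the set $I$ is
open. Thus $\eps_n\in I$. Letting $n\rightarrow\infty$, and then
$L\rightarrow\infty$ if $L'=\infty$, we conclude that the solution from Step 1
dominates $\tilde Z$. That solution is itself negative, by \eqref{ab}.

\emph{Step 4: decay for $r<2$ and $L=\infty$.}
The function $\nu$ equals a constant $-m\leq0$ for $x\geq x_0-1$, say. Let $Z_L$ be
the solutions approximating $Z$ in Step 1. For large $L$, $\nu_L$ has exactly $m$
jumps $y_1>\dots>y_m$ in $(x_0,L)$. They tend to infinity with $L$, and
$Z_L(y_i)=-(2i-1)\pi$. The difference between $\nu_L$ and $-\sum_j1_{(0,y_j)}$ is
supported in $(0,x_0)$ and is uniformly $O(1/x)$. Since the kernel of
$\mathcal K_L$ is at most $\kappa(x-y)-\kappa(x+y)$, \eqref{ab} gives
$$-(2i-1)\pi\geq-2\pi\sum_{j=1}^m\int_{-\infty}^{y_j-y_i}\kappa(y)\,dy-o(1).$$
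Summing over $i$ and using that $\kappa$ is even, we obtain
$m^2\leq\kappa_0m^2$. Hence $m=0$. Thus $\nu$ has bounded support, and $Z$ decays
exponentially by \eqref{ab}.
\end{proof}

\subsection{Low temperature}

For the critical XXZ chain, conformal field theory predicts the following
result, which corresponds to central charge $1$ \cite{a,bcn}.

\begin{theorem}\label{ct}
Let $(J_x,J_y,J_z)=(\cos\lambda,1,1)$, where $0\leq\lambda<\pi$. Then, as
$\beta\rightarrow\infty$,
$$f(\beta)=e_0-\frac{\pi}{6v\beta^2}+o(\beta^{-2}),\qquad v=\frac{2\pi\sin\lambda}\lambda.$$
\end{theorem}

The proof is a real-variable version of the dilogarithm argument of Destri and
de Vega \cite{dv2}.

\begin{proof}
By Theorem~\ref{mt}, we must show that $b\int_0^\infty E\saw Z\,dx\rightarrow-\pi^2/6$.
Fix a smooth function $\chi$ that increases from $0$ on $(-\infty,1]$ to $1$ on
$[2,\infty)$. For large $\Lambda$, let $\chi_\Lambda=\chi(b|E|/\Lambda)$. All
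$O$-estimates below are uniform in $b$.

We first show that the support of $\chi_\Lambda$ contributes little. For $x>0$, put
$t=bE(x)$ and $\alpha=-E/E'=\tanh x$. Then $t\partial_t=-\alpha\partial_x$ and
$bE\,dx=\alpha\,|dt|$. We have $Z=-t+W$. By \eqref{wb}, the $j$th derivatives of
$W$, $\alpha$ and $\chi_\Lambda$ with respect to $t$ are $O(t^{-j})$. Since $\Phi$
has mean zero, it has a bounded primitive. Integrating by parts in $t$, twice and
once respectively, we obtain
\begin{equation}\label{o1}
\int_0^\infty\chi_\Lambda\,bE\saw Z\,dx=O(1/\Lambda),\qquad
\int_0^\infty\chi_\Lambda'\,\Phi(Z)\,dx=O(1/\Lambda).
\end{equation}
There are no boundary terms, since $\alpha\rightarrow0$ as $t\rightarrow\infty$.
Moreover,
\begin{equation}\label{o2}
\chi_\Lambda\saw Z=u_1'+u_2,\qquad u_1=\frac{\chi_\Lambda}{Z'}\,\Phi(Z),\qquad
u_2=-\left(\frac{\chi_\Lambda}{Z'}\right)'\Phi(Z).
\end{equation}
Both $u_j$ are $O(1/|t|)$ and vanish for $|t|<\Lambda$, so
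$\|u_j\|_1=O(1/\Lambda)$. Consequently,
$\|G'*(\chi_\Lambda\saw Z)\|_1=O(1/\Lambda)$.

Let $u=(1-\chi_\Lambda)\saw Z\,1_{(0,\infty)}$. This function is bounded and
integrable. For fixed $\Lambda$, its support moves to infinity as
$b\rightarrow\infty$, so $\alpha\rightarrow1$ there. As
$\int|u\,bE'|\,dx\leq2\pi\Lambda$ and $-bE'=Z'-W'$, we get
$$b\int_0^\infty E\saw Z\,dx=\int uZ'\,dx-\int uW'\,dx+O(1/\Lambda)+o(1).$$
Since $Z(\infty)=0$, \eqref{o1} shows that the first integral on the right is
$$\Phi(0)+\int_0^\infty\chi_\Lambda'\,\Phi(Z)\,dx=-\frac{\pi^2}6+O(1/\Lambda).$$
In the second one, we insert $W'=G'*\saw Z$ and
$\saw Z(y)=u(y)-u(-y)+\chi_\Lambda\saw Z(y)$. The first term contributes $0$, as
$G'$ is odd. The second contributes $-\iint u(x)G'(x+y)u(y)\,dx\,dy$, which tends
to $0$ since $xG'(x)$ is integrable. The third contributes $O(1/\Lambda)$. It
remains to let first $b$ and then $\Lambda$ tend to infinity.
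\end{proof}

Near the critical line, the XYZ chain should be described by the sine-Gordon model
\cite{l}. We can confirm this for the free energy, in the sense that its scaling
limit is given by the formula proposed for that model in \cite{dv1}.

\begin{corollary}\label{sc}
Fix $2\leq r<\infty$ and let $L,\beta\rightarrow\infty$ with
$4v\beta e^{-L}\rightarrow\mu>0$. The equation
$z(\theta)=\mu\sinh\theta+(G*\saw z)(\theta)$ has a unique real odd solution and,
with $\chi$ as above,
$$v\beta^2(f(\beta)-e_0)\rightarrow-\frac\mu\pi\lim_{\Lambda\rightarrow\infty}
\int_0^\infty\left(1-\chi\left(\frac{\mu\sinh\theta}\Lambda\right)\right)
\sinh\theta\,\saw{z(\theta)}\,d\theta.$$
\end{corollary}

\begin{proof}
As in \eqref{o2}, any solution satisfies $\saw z=u_1'+u_2$, with $u_j$ bounded and
integrable. The difference $u$ of two such functions is thus in the Sobolev space
$H^{-1}$, and $G*u\in H^1\cap L^1$. This justifies \eqref{mo} and proves uniqueness.

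We have $-bE(L+\theta)\rightarrow\mu\sinh\theta$ locally uniformly. The
compactness argument in Lemma~\ref{cl} then shows that $z$ exists and that
$Z(L+\theta)\rightarrow z(\theta)$. For large $\Lambda$, the support of
$\chi_\Lambda$ in $(0,L)$ is contained in $(0,L-1)$. There, $-E/E'$ and its
derivatives are bounded uniformly in $L$. Hence the first estimate in \eqref{o1}
remains valid, with the integral taken over $(0,L)$. On the remaining part of the
integral in \eqref{fe}, we substitute $x=L-\theta$ and use dominated convergence.
\end{proof}

\subsection{The XXZ chain in a magnetic field}\label{fs}

We now take $r=\infty$, so that $J_x=J_y=1/\cosh\lambda$ and $J_z=1$ with
$\lambda\geq0$. Then $L=\pi^2/2\lambda$ and $v=2\pi\tanh(\lambda)/\lambda$. Negative
values of $\beta$ describe the ferromagnet. We keep the notation $e_0$ for the
ground state energy of the antiferromagnet in zero field.

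\begin{theorem}\label{gt}
Let $\beta$ and $h$ be real, and put $b=v\beta$ and $Y_0=0$. The Gaudin--Takahashi
equations
\begin{equation}\label{tba}
\log Y_m=-\delta_{m,1}\sum_{j\in\mathbb Z}\frac b{\cosh(x+2jL)}
+s*\log\big((1+Y_{m-1})(1+Y_{m+1})\big),\qquad m\geq1,
\end{equation}
have a unique positive solution such that each $\log Y_m$ is bounded and
$m^{-1}\log Y_m\rightarrow2|h|$ uniformly on $\mathbb R$. Moreover,
\begin{equation}\label{gf}
\lim_{N\rightarrow\infty}\frac1N\log\Tr e^{-\beta H_N+h\sum_j\sigma_j^z}
=-\beta e_0+\int_{-\infty}^\infty s(x)\log(1+Y_1(x))\,dx.
\end{equation}
\end{theorem}

We follow the route through functional relations taken in \cite{k1,kss}, and
prove the assumption on zeros that it requires. Redefine $[x]=\sin(\lambda x/\pi)$,
or $[x]=x$ if $\lambda=0$. Then $\dot\ell_y$ has Fourier transform
$\pi e^{-y|\xi|}$. On $\mathbb C^{m+1}$, let
$S=\operatorname{diag}(m/2,\dots,-m/2)$, let $S^+$ have the superdiagonal entries
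$|[2j\eta][2(m+1-j)\eta]|^{1/2}$, $1\leq j\leq m$, and let $S^-$ be its transpose.
Put
$$R^{(m)}(x)=\begin{pmatrix}[x+2\eta S]&\ti S^-\\ \ti S^+&[x-2\eta S]\end{pmatrix}.$$
The case $m=1$ is the six-vertex $R$-matrix, which satisfies
\eqref{ru}--\eqref{rh}. Define $\mathbf T_m(x)$ as in \eqref{qtm}, with $R$
replaced by $R^{(m)}$ and with $e^{2hS}$ inserted as the first factor in the
trace. These operators commute and satisfy the fusion relations \cite{kr,kss}
\begin{equation}\label{tsy}
\mathbf T_m(x+\eta)\mathbf T_m(x-\eta)=F_m(x)+\mathbf T_{m-1}(x)\mathbf T_{m+1}(x),\qquad m\geq1,
\end{equation}
where $\mathbf T_0=\phi$ and $F_m(x)=\phi(x+(m+1)\eta)\phi(x-(m+1)\eta)$.

The matrices $R^{(m)}$ satisfy \eqref{rs}. Hence, for real $x$, $\mathbf T_m(x)$
has the form \eqref{cp}, with positive weights in the sum. The proof of
Proposition~\ref{pp}, applied to $\mathbf T_1$, gives a positive definite common
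eigenvector of all $\mathbf T_m(x)$, which is continuous in $\eps$. Its eigenvalues
$T_m(x)$ are non-negative on $\mathbb R$, where they equal the spectral radii.

\begin{lemma}\label{al}
If $|\eps|<\pi/2$ and $m\geq1$, then $T_m$ has no zeros in the strip
$|\operatorname{Im}x|\leq\pi/2$. For small $|\eps|$ and $m\geq0$,
\begin{equation}\label{tb}
\log T_m(x)=\log\Tr e^{2hS}+2n\ell_{(m+1)\pi/2}(x)+O(n|\eps|),
\end{equation}
uniformly in $m$, $n$ and $x\in\mathbb R$.
\end{lemma}

\begin{proof}
The matrix $R^{(m)}(x+\eta)$ splits into blocks of size at most two. For real $x$,
each block is $|[x+(m+1)\eta]|$ times a unitary matrix. Thus, for $\eps=0$ the
eigenvector is the identity matrix, and
$$T_m(x)=\Tr e^{2hS}\,[x+(m+1)\eta]^n[x-(m+1)\eta]^n.$$
This function has no zeros in the strip. For $|\eps|<\pi/2$ and real $x$,
\eqref{tsy} gives
$$|T_m(x\pm\eta)|^2\geq F_m(x)>0,$$
so no zero can enter through the boundary as $\eps$ varies. Nor can a zero come in
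from infinity, since $T_m$ is periodic if $\lambda>0$ and is a polynomial with
leading term $\Tr e^{2hS}\,x^{2n}$ if $\lambda=0$. This proves the first statement.

The difference $R^{(m)}(x+w)-R^{(m)}(x+\eta)$ is diagonal, with norm at most
$C|\eps|\,|[x+(m+1)\eta]|$. Hence, as a positive definite matrix,
$\mathbf T_m(x)1$ lies within factors $e^{O(n|\eps|)}$ of its value at $\eps=0$.
The same then holds for the spectral radius.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gt}]
Given two solutions, let $\delta_m=\sup|\log Y_m-\log\tilde Y_m|$ and $\delta_0=0$.
Since $\int s=1/2$ and $\log(1+e^t)$ has Lipschitz constant $1$, we have
$2\delta_m\leq\delta_{m-1}+\delta_{m+1}$. Thus $\delta_m/m$ is non-decreasing. As it
tends to $0$, the solutions coincide.

For existence, take $\eps=b/2n$ with $n$ large, and define
$Y_m=T_{m-1}T_{m+1}/F_m$. If $u$ is analytic and of at most polynomial growth in
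the closed strip, Cauchy's formula gives
$u=s*(u(\,\cdot+\eta)+u(\,\cdot-\eta))$ on $\mathbb R$. By Lemma~\ref{al}, this
applies to $\log T_m$, and \eqref{tsy} becomes
\begin{equation}\label{ty}
\log T_m=s*\log F_m+s*\log(1+Y_m),\qquad m\geq1.
\end{equation}
On the real line,
\begin{equation}\label{fl}
\log F_m=2n\left(\ell_{m\pi/2+\eps}+\ell_{(m+2)\pi/2-\eps}\right).
\end{equation}
For $m\geq2$, $F_m$ has no zeros in the strip, and
$F_m(x+\eta)F_m(x-\eta)=F_{m-1}(x)F_{m+1}(x)$. It follows that $Y_m$ satisfies
\eqref{tba} exactly. For $m=1$, we obtain \eqref{tba} with the first term on the
right replaced by
$$2n\left(\ell_{\pi/2-\eps}-\ell_{\pi/2+\eps}-\ell_{3\pi/2-\eps}
+s*(\ell_{\pi+\eps}+\ell_{2\pi-\eps})\right).$$
The bracket vanishes at $\eps=0$. With $q=e^{-\pi|\xi|/2}$, its derivative there
has Fourier transform
$$\pi\left(-2q+q^3+\frac{q(q^2-q^4)}{1+q^2}\right)=-2\pi\hat s(\xi).$$
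Thus, the equation for $m=1$ holds up to a uniform error $O(1/n)$.

By \eqref{tb} and \eqref{fl}, $\log Y_m=2m|h|+O(\log(m+1))$, uniformly in $x$ and
$n$. The equations then give equicontinuity in $x$. Along a subsequence, all $Y_m$
therefore converge locally uniformly as $n\rightarrow\infty$, to a solution with
the required properties.

Proposition~\ref{tp} holds for $T_1$, with $-\beta f(\beta)$ replaced by the
left-hand side of \eqref{gf}. Indeed, the operators $\mathbf M_j$, $U_j$ and
$\mathsf H_j$ commute with the total spin. Up to factors independent of $N$, the
weight $e^{h\sum\sigma^z}$ can thus be shared equally among the $\mathbf M_j$ in
H\"older's inequality, and the singular values can be compared in each spin sector.
Finally, \eqref{ty} and \eqref{fl} give
$$\log\frac{T_1(0)}{|[2\eta]|^{2n}}=(s*\log(1+Y_1))(0)
+b\,\big(s*(\dot\ell_{\pi/2}-\dot\ell_{3\pi/2})\big)(0)+O(1/n).$$
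The function multiplying $b$ has Fourier transform
$\pi e^{-\pi|\xi|}\tanh(\pi|\xi|/2)$. Its value at $0$ is therefore the limit of
$g'(0)/2$ as $r\rightarrow\infty$ (and $L\rightarrow\infty$ if $\lambda=0$). By
\eqref{ez}, we arrive at \eqref{gf}.
\end{proof}

\end{document}
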